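\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rmq}[theo]{Remark}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Curr}{\mathrm{Curr}}
\newcommand{\PCurr}{\mathbb{P}\mathrm{Curr}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hd}{\widehat{d}}
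\newcommand{\oG}{\overline{G}}
\newcommand{\hD}{\widehat{\Delta}}
\renewcommand{\labelenumi}{(\theenumi)}

\title{North-South dynamics and convergence of orbits for automorphisms of hyperbolic groups on spaces of relative currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a hyperbolic group, possibly with torsion, and let $\phi\in\Out(G)$ be exponentially growing. We show that $\phi$ has uniform North-South dynamics on the projective space of currents relative to its polynomial subgroups, and that the poles are finite dimensional simplices. Guerch proved this for free groups. We also show that every orbit of a fixed power of $\phi$ converges, with exact polynomial-exponential asymptotics. The main tool is a Banach space on which every automorphism has essential spectral radius at most $1$.
\end{abstract}

\section{Introduction}

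Let $G$ be an infinite Gromov hyperbolic group and let $\phi\in\Out(G)$. Write $|g|_\infty$ for the stable word length of $g\in G$. The element $g$ is \emph{polynomially growing} if $|\phi^n(g)|_\infty$ is bounded by a polynomial in $n\geq 0$. It is \emph{exponentially growing} if $|\phi^n(g)|_\infty\geq c\theta^n$ for some $c>0$ and $\theta>1$. When such an element exists, $\phi$ is also called \emph{exponentially growing}. Let $\cA(\phi)$ be the set of conjugacy classes of maximal infinite subgroups of $G$ consisting of polynomially growing elements. This is a finite, almost malnormal family of quasiconvex subgroups, by Levitt~\cite{Lev2} for free groups, by Dahmani and Krishna~\cite{DK} for torsion-free groups, and by Theorem~\ref{intro3} below in general.

With such a family $\cA$ one associates the cone $\Curr(G,\cA)$ of invariant Radon measures on the space of lines of $G$ that are not carried by $\cA$, and its compact projectivization $\PCurr(G,\cA)$. For $\cA=\varnothing$ these are the geodesic currents of Bonahon~\cite{Bon}. The relative version was introduced for free groups by Gupta~\cite{Gup} and Guerch~\cite{Gue1}. Guerch~\cite[Theorem~1.2]{Gue2} proved that, when $G$ is free of rank at least $3$, an exponentially growing $\phi$ has North-South dynamics on $\PCurr(G,\cA(\phi))$. The poles need not be points, so that theorem leaves open whether an individual orbit converges. We extend it to all hyperbolic groups and determine the asymptotics of every orbit.

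\begin{theo}[see Sections~\ref{sec:NS} and~\ref{sec:poles}]\label{intro1}
Let $G$ be a hyperbolic group and let $\phi\in\Out(G)$ be exponentially growing. There exist disjoint, nonempty, $\phi$-invariant, finite dimensional simplices $\Delta_\pm(\phi)\subseteq\PCurr(G,\cA(\phi))$ and an integer $p\geq1$ with the following properties.
\begin{enumerate}
\item If $\cK$ is a compact set disjoint from $\Delta_\mp(\phi)$ and $U$ is a neighborhood of $\Delta_\pm(\phi)$, then $\phi^{\pm n}(\cK)\subseteq U$ for all large $n$.
\item If $[\mu]\notin\Delta_-(\phi)$, there exist $\lambda>1$, an integer $k\geq0$ and a nonzero current $\mu_\infty$ such that
\begin{equation}\label{eq:asympt}
\lim_{n\to\infty}\frac{\phi^{pn}(\mu)}{n^k\lambda^{pn}}=\mu_\infty,\qquad \phi^p(\mu_\infty)=\lambda^p\mu_\infty,\qquad[\mu_\infty]\in\Delta_+(\phi).
\end{equation}
Only finitely many pairs $(k,\lambda)$ occur. Every orbit of $\phi^p$ in $\PCurr(G,\cA(\phi))$ converges, in each direction, to a fixed point of $\phi^p$.
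\item The currents in $\Delta_\pm(\phi)$, extended by zero, are locally finite on the space of all lines. In other words, they are ordinary geodesic currents.
\end{enumerate}
\end{theo}

By Assertion~(3), the same simplices lie in $\PCurr(G,\cA)$ whenever $\cA\leq\cA(\phi)$, that is, whenever the subgroups in $\cA$ are conjugate into subgroups in $\cA(\phi)$. Let $K_{PG}(\phi)\subseteq\PCurr(G,\cA)$ be the set of classes of currents supported on lines carried by $\cA(\phi)$. Let $\hD_\pm(\phi)$ be the convex hull of $\Delta_\pm(\phi)\cup K_{PG}(\phi)$.

\begin{theo}[see Section~\ref{sec:smaller}]\label{intro2}
Let $G$, $\phi$ and $p$ be as in Theorem~\ref{intro1}, and let $\cA\leq\cA(\phi)$ be any $\phi$-invariant malnormal subgroup system, for instance $\cA=\varnothing$. If $\cK\subseteq\PCurr(G,\cA)$ is compact and disjoint from $\hD_\mp(\phi)$, and $U$ is a neighborhood of $\Delta_\pm(\phi)$, then $\phi^{\pm n}(\cK)\subseteq U$ for all large $n$. Every $[\mu]\notin\hD_-(\phi)$ satisfies~\eqref{eq:asympt} for some $k$, $\lambda>1$ and $\mu_\infty\neq0$. The currents in $\hD_-(\phi)$ grow at most polynomially under iteration of $\phi$.
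\end{theo}

The set $\hD_-(\phi)$ is compact, invariant and disjoint from $\Delta_+(\phi)$, so its complement is exactly the basin of attraction of $\Delta_+(\phi)$. Guerch~\cite[Theorem~1.3]{Gue2}, following Clay and Uyanik~\cite{CU}, proved the first assertion when $G$ is free, $\phi$ preserves a corank one free factor, and $\cA$ is the meet of $\cA(\phi)$ with that factor. We do not describe the dynamics inside $K_{PG}(\phi)$. This set is empty in Theorem~\ref{intro1}.

In order to allow torsion, we prove the following extension of the main theorem of~\cite{DK}.

\begin{theo}[see Section~\ref{sec:flaring}]\label{intro3}
Let $G$ be an infinite hyperbolic group and let $\Phi$ be an automorphism with outer class $\phi$. Then $\cA(\phi)=\cA(\phi^{-1})$ is a malnormal subgroup system, and every element of infinite order which is not conjugate into it is exponentially growing. For some $q\geq1$, the group $G\rtimes_{\Phi^q}\ZZ$ is hyperbolic relative to the suspensions of the subgroups in $\cA(\phi)$.
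\end{theo}

\begin{coro}\label{intro4}
Let $G$, $\phi$ and $p$ be as in Theorem~\ref{intro1}. If $g\in G$ is not polynomially growing, there exist $\lambda>1$ and an integer $k\geq0$ such that $|\phi^{pn}(g)|_\infty/(n^k\lambda^{pn})$ has a finite positive limit.
\end{coro}

The model for these results is Thurston's description of the action of a pseudo-Anosov map on measured foliations~\cite{Thu}. For currents on free groups, North-South dynamics was established by Martin~\cite{Mar} for atoroidal fully irreducible automorphisms, by Lustig and Uyanik~\cite{LU,Uya} for atoroidal automorphisms, and by Gupta~\cite{Gup} for relatively fully irreducible ones. Lustig and Uyanik~\cite[Theorem~1.2]{LU} also proved the convergence of orbits of \emph{rational} currents, when $\phi$ is atoroidal and $\phi^{\pm1}$ have train track representatives. To our knowledge, Theorem~\ref{intro1}~(2) is new already for free groups. Coulon, Hilion, Horbez and Levitt~\cite{CHHL} showed that conjugacy classes in toral relatively hyperbolic groups grow like $n^k\lambda^n$ up to multiplicative constants. Their theorem includes the case $\lambda=1$, which Corollary~\ref{intro4} does not; the corollary provides a limit and allows torsion. For free groups, the relative hyperbolicity in Theorem~\ref{intro3} is due to Gautero--Lustig, Ghosh and Dahmani--Li~\cite{GaL,Gho,DL}. The atoroidal case with torsion is treated in~\cite{DKM}.

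Here is an outline of the proofs. The arguments of~\cite{LU,Uya,Gue2} build the poles from train tracks and substitutions. We obtain them from spectral theory instead. In Section~\ref{sec:operator} we consider functions on pairs of points that are additive along geodesics up to a bounded error. An automorphism multiplies the norm of such a function by at most $5$, provided that the function vanishes on a large enough ball (Proposition~\ref{prop:LY}). Since the factor $5$ serves for all powers of the automorphism, the spectrum outside the closed unit disc is discrete. Relative currents are linear forms on these functions, and in Section~\ref{sec:stable} positivity yields the simplices and the asymptotics. Up to that point no structure theory of automorphisms is used. Section~\ref{sec:poly} proves Theorem~\ref{intro3} and shows that a current relative to $\cA(\phi)$ either grows or decays exponentially. Section~\ref{sec:main} completes the proofs. We never use density of rational currents.

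Several ideas are borrowed. Proposition~\ref{prop:LY} is an inequality of the type used by Ionescu Tulcea--Marinescu~\cite{IM} and Hennion~\cite{Hen} to prove quasi-compactness. Our functions are relatives of Brooks' counting quasimorphisms and of the hyperbolic metric potentials of~\cite{CRS}. Lemma~\ref{lem:transfer} uses the mass transport principle~\cite{BLPS}, and Proposition~\ref{prop:flaring} adapts Gersten's corridor argument~\cite{Ger}. The proof of Theorem~\ref{intro3} follows the scheme of~\cite{DK} and rests on~\cite{DL}. The additional ingredient is a tree of cylinders, in the sense of~\cite{GL1}, which reduces splittings over finite groups to free products.

\section{Preliminaries}

Throughout, $G$ is an infinite hyperbolic group with a word metric $d$, and $\oG=G\cup\partial G$. Geodesics are parametrized by intervals of $\ZZ$ and have their endpoints in $\oG$. We write $[x,y]$ for any geodesic from $x$ to $y$, and $N_r(Y)$ for the closed $r$-neighborhood of $Y$. A \emph{line} is an element of the space $\partial^2G$ of ordered pairs of distinct points of $\partial G$. The letter $C$ denotes positive constants whose value may change from one occurrence to the next.

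\subsection{Malnormal subgroup systems and the relative metric}

A \emph{malnormal subgroup system} is a finite, possibly empty, set $\cA=\{[A_1],\ldots,[A_r]\}$ of conjugacy classes of infinite quasiconvex subgroups such that $A_i\cap gA_jg^{-1}$ is finite unless $i=j$ and $g\in A_i$. Its stabilizer in $\Out(G)$ is denoted by $\Out(G,\cA)$. The sets $Y=gA_i$ are the \emph{peripheral cosets}. We write $\partial Y$ for the limit set of $Y$, and $\overline Y=Y\cup\partial Y$.

The group $G$ is hyperbolic relative to $\cA$~\cite[Theorem~7.11]{Bow2}. For each $r$, the diameter of $N_r(Y)\cap N_r(Y')$ is bounded uniformly over distinct peripheral cosets $Y,Y'$. So the sets $\partial Y$ are pairwise disjoint. The sets $\partial^2Y$ form a locally finite family of closed subsets of $\partial^2G$, and their union $\partial^2\cA$ is the set of \emph{peripheral lines}. We consider the open sets
$$\partial^2(G,\cA)=\partial^2G-\partial^2\cA,\qquad \Omega=(\oG\times\oG)-\big(\partial^2\cA\cup\{(\xi,\xi)\mid\xi\in\partial G\}\big).$$
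Fix $\sigma$ such that every geodesic with both endpoints in $\overline Y$ lies in $N_\sigma(Y)$, and every ray ending in $\partial Y$ eventually lies in $N_\sigma(Y)$.

Let $\hG=G\cup\bigcup_Y\partial Y$. Join two points of $\hG$ by an edge if they are at $d$-distance $1$ or lie in a common $\overline Y$, and let $\hd$ be the resulting graph metric. A geodesic of this graph between points of $G$ has all its vertices in $G$, so $\hd$ extends the usual relative word metric. A \emph{finite line} is a nonperipheral line with both endpoints in $\hG$.

We say that $y\in G$ is \emph{between} $x,z\in\oG$ if some geodesic $[x,z]$ meets the ball of radius $r_0$ about $y$. Here $r_0\geq\sigma$ is a constant, chosen so large that the following hold.
\begin{itemize}
\item[(B1)] A point of $[x,z]$ nearest to $y\in G$ is between $x$ and $y$, and between $y$ and $z$.
\item[(B2)] Let $x,y\in G\cup\partial Y$. Let $u$ be a point of $Y$ nearest to $x$ if $x\in G$, and $u=x$ otherwise. Define $v$ from $y$ in the same way. Suppose that $u,v$ are not two points of $G$ at distance at most $r_0$. If $u\in G$, then $u$ is between $x$ and $v$. If $v\in G$, then $v$ is between $x$ and $y$.
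\item[(B3)] Each vertex of a $\hd$-geodesic joining $x,z\in G$ is between $x$ and $z$.
\end{itemize}
The first two are the usual properties of projections to quasiconvex sets, and the third is~\cite[Lemma~8.8]{Hru}.

Fix $L$ such that $2L-1$ exceeds the diameters of the sets $N_\sigma(Y)\cap N_\sigma(Y')$ with $Y\neq Y'$. Adapting the terminology of~\cite{Hru}, we call a vertex $c(t)$ of a geodesic $c$ a \emph{transition point} if $c([t-L,t+L])$ is defined and is contained in no $N_\sigma(Y)$. Let $K$ be the set of pairs of endpoints of geodesics having $1$ as a transition point. By the Arzel\`a--Ascoli theorem and the choice of $\sigma$, it is a compact subset of $\Omega$.

\begin{lem}\label{lem:transition}
A geodesic representing a nonperipheral line has a transition point. If a geodesic $[x,y]$ has only $\tau<\infty$ transition points, then $x,y\in\hG$ and $\hd(x,y)\leq C(1+\tau)$.
\end{lem}

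\begin{proof}
Remove the transition points and the vertices at distance less than $L$ from an endpoint. At most $\tau+1$ intervals remain. By the choice of $L$, each of them lies in a single $N_\sigma(Y)$. Hence it has $\hd$-diameter at most $2\sigma+1$, and its ideal endpoints, if any, are in $\partial Y$. Both assertions follow.
\end{proof}

\subsection{Relative currents and test functions}

A \emph{current} on $(G,\cA)$ is a Radon measure on $\partial^2(G,\cA)$ invariant under $G$ and under the flip of the two coordinates. The cone $\Curr(G,\cA)$ of currents carries the weak-$*$ topology. If $\Phi$ represents $\phi\in\Out(G,\cA)$, then $\Phi$ extends to a homeomorphism of $\oG$ which preserves $\hG$ and, acting diagonally, $\Omega$. We set $\phi(\mu)=\Phi_*\mu$. A nonzero current is \emph{ergodic} if every Borel set invariant under $G$ and the flip is null or conull.

A \emph{test function} is a function $f\colon\oG\times\oG\to\CC$ with compact support in $\Omega$ which is H\"older in the following sense: there exist $C,\epsilon>0$ such that replacing one argument $x$ by $x'$ changes $f$ by at most $Ce^{-\epsilon d(1,[x,x'])}$. Let $\cD$ be the space of test functions. Stability of quasigeodesics shows that $f\circ\Phi\in\cD$ if $f\in\cD$. The topology of $\oG$ is induced by a metric bounded by $Ce^{-\epsilon d(1,[x,x'])}$ (see~\cite[Chapter~11]{CDP}), and $\cD$ contains the Lipschitz functions with compact support in $\Omega$. Thus test functions determine currents and their convergence.

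Fix $f_0\in\cD$ with $f_0\geq0$, and $f_0\geq1$ on $K$. Set
$$\|\mu\|=\int f_0\,d\mu.$$
By Lemma~\ref{lem:transition}, every compact subset of $\partial^2(G,\cA)$ is covered by finitely many translates of $\{f_0>1/2\}$. It follows that $\|\mu\|>0$ for $\mu\neq0$, and that $\{\mu\mid\|\mu\|=1\}$ is compact and metrizable. We identify this set with $\PCurr(G,\cA)$. By compactness, $\|\phi^{\pm1}(\mu)\|\leq C\|\mu\|$ with $C$ depending on $\phi$.

\section{A quasi-compact operator}\label{sec:operator}

In this section, $\cA$ is an arbitrary malnormal subgroup system. We embed $\Curr(G,\cA)$ in the dual of a Banach space on which every element of $\Out(G,\cA)$ has essential spectral radius at most $1$.

\subsection{Quasi-additive functions}

\begin{defi}
Let $F\colon\hG\times\hG\to\CC$ be invariant under the diagonal action of $G$. Its \emph{defect} $D(F)$ is the supremum of $|F(x,y)+F(y,z)-F(x,z)|$ over all $x,z\in\hG$ and all $y\in G$ between $x$ and $z$. Set
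$$\|F\|=D(F)+\sup\{|F(x,y)|\mid\hd(x,y)\leq1\}.$$
The function $F$ is \emph{quasi-additive} if $\|F\|<\infty$.
\end{defi}

\begin{lem}\label{lem:linear}
There exists $C$ such that $|F(x,y)|\leq C\|F\|(1+\hd(x,y))$ for every quasi-additive $F$ and all $x,y\in\hG$.
\end{lem}

\begin{proof}
Let $x_0,\ldots,x_m$ be a $\hd$-geodesic with endpoints in $G$. By (B3), the point $x_i$ is between $x_0$ and $x_{i+1}$, so $|F(x_0,x_{i+1})|\leq|F(x_0,x_i)|+\|F\|$. This settles the case $x,y\in G$. If $x\in\partial Y$ and $y\neq x$, then some $x'\in Y$ is between $x$ and $y$, and $|F(x,y)|\leq|F(x',y)|+\|F\|$. The second variable is treated in the same way. The case $x=y$ is immediate.
\end{proof}

The point of the next proposition is that its first constant does not depend on the automorphism.

\begin{prop}\label{prop:LY}
Let $\Phi$ be an automorphism of $G$ which preserves $\cA$. There exists $R=R(\Phi)$ such that every quasi-additive function $F$ satisfies
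$$\|F\circ\Phi\|\leq5\|F\|+4\max_{d(1,g)\leq R}|F(1,g)|.$$
\end{prop}

\begin{proof}
Write $x'=\Phi(x)$, and let $m$ denote the maximum in the statement, with $R$ sufficiently large in terms of $\Phi$.

Let $y$ be between $x$ and $z$, and let $c$ be a point of $[x',z']$ nearest to $y'$. Stability of quasigeodesics gives $d(c,y')\leq R$. By (B1), the point $c$ is between any two of $x',y',z'$. Cutting each of the three terms at $c$, we obtain
$$|F(x',y')+F(y',z')-F(x',z')|\leq3D(F)+|F(c,y')+F(y',c)|\leq3D(F)+2m.$$

Now let $\hd(x,y)\leq1$. If $x,y\in G$ and $d(x,y)\leq1$, then $|F(x',y')|\leq m$. Otherwise $x,y\in\overline Y$ for some peripheral coset $Y$. The set $\Phi(Y)$ is at Hausdorff distance at most $R_1=R_1(\Phi)$ from a peripheral coset $Y'$. Let $u,v\in\overline{Y'}$ be the points associated with $x',y'$ in (B2). If $u,v\in G$ and $d(u,v)\leq r_0$, then $d(x',y')\leq2R_1+r_0$ and $|F(x',y')|\leq m$. If not, we cut at $v$ and then at $u$, omitting the cut at an ideal point. This gives
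$$|F(x',y')|\leq|F(u,v)|+2D(F)+2m.$$
Since $\hd(u,v)\leq1$, the proposition follows by adding the two estimates.
\end{proof}

\subsection{Counting functions and currents}

For $f\in\cD$ and $x,y\in\hG$, we define the \emph{counting function}
$$F_f(x,y)=\sum_{g\in G}f(g^{-1}x,g^{-1}y),$$
and we write $F_0=F_{f_0}$. Note that $F_{f\circ\Phi}=F_f\circ\Phi$. Given a geodesic $c$ and $g\in G$, let $t_g$ be the parameter of a point of $c$ nearest to $g$.

\begin{lem}\label{lem:counting}
Let $f\in\cD$.
\begin{enumerate}
\item There exists $C_f$ such that, if $c$ is a geodesic from $x$ to $y$ and $c|_I$ is a subgeodesic from $x'$ to $y'$, then
$$\sum_{g\in G}\big|\mathbf 1_I(t_g)f(g^{-1}x,g^{-1}y)-f(g^{-1}x',g^{-1}y')\big|\leq C_f.$$
\item The sum defining $F_f$ has finitely many nonzero terms, and $F_f$ is quasi-additive.
\item The ratio of $1+F_0$ and $1+\hd$ is bounded above and below by positive constants on $\hG\times\hG$. Moreover, $F_0\geq1$ on finite lines.
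\end{enumerate}
\end{lem}

\begin{proof}
Choose $R$ such that every geodesic whose pair of endpoints is in $\Supp(f)$ passes within $R$ of $1$.

(1) Only elements $g$ within $R$ of $c$ contribute, and there are boundedly many of them for each value of $t_g$. If $t_g$ is at distance more than $2R$ from $I$, both terms vanish. If $t_g\in I$ is at distance $j$ from the set of finite endpoints of $I$, then the parts of $c$ outside $I$ are at distance at least $j-R$ from $g$, so the difference is $O(e^{-\epsilon j})$. Boundedly many elements $g$ remain. Summing over $j$ proves (1).

(2) There exists $N$ such that $f(g^{-1}x,g^{-1}y)=0$ whenever $c([t_g-N,t_g+N])$ is defined and lies in some $N_\sigma(Y)$. Otherwise, translating by $g^{-1}$ and taking a limit, we would find a peripheral line in $\Supp(f)$. Hence the sum is finite for $x,y\in\hG$, and it has boundedly many nonzero terms when $\hd(x,y)\leq1$.

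By (1), the quantity $F_f(x,y)+F_f(y,z)-F_f(x,z)$ is uniformly bounded when $y\in[x,z]$. Moving $y\in G$ to an adjacent vertex changes $f(g^{-1}x,g^{-1}y)$ by $O(e^{-\epsilon d(g,y)})$, and only elements $g$ in a bounded neighborhood of $[x,y]$ matter. So $F_f(x,y)$ changes by a bounded amount, and so does $F_f(y,z)$. Thus $D(F_f)<\infty$.

(3) The value $F_0(x,y)$ is at least the number of transition points of $[x,y]$. Apply Lemmas~\ref{lem:transition} and~\ref{lem:linear}.
\end{proof}

The following lemma turns inequalities between counting functions into inequalities valid for all currents.

\begin{lem}\label{lem:transfer}
Let $f\in\cD$ be real valued. Suppose that $F_f$ is bounded below on $G\times G$ and is nonnegative on finite lines. Then $\int f\,d\mu\geq0$ for every $\mu\in\Curr(G,\cA)$.
\end{lem}

\begin{proof}
Suppose that $G$ preserves a $\sigma$-finite measure $\rho$ on a space $X$, and that a measurable function $m$ on $X\times G\times G$ is invariant under the diagonal action. A change of variable in each term gives
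\begin{equation}\label{eq:MTP}
\int\sum_{u\in G}m(x,1,u)\,d\rho(x)=\int\sum_{g\in G}m(x,g,1)\,d\rho(x),
\end{equation}
provided that one side, and hence both, is finite for $|m|$. We think of $m(x,g,u)$ as a mass sent from $g$ to $u$.

Let $Z$ be the invariant Borel set of finite lines. Taking $m(\ell,g,u)=f(g^{-1}\ell)f_0(u^{-1}\ell)/F_0(\ell)$ in~\eqref{eq:MTP}, we get
$$\int_Zf\,d\mu=\int_Z\frac{f_0F_f}{F_0}\,d\mu\geq0.$$
We may therefore assume that $\mu(Z)=0$. By Lemma~\ref{lem:transition}, for almost every $\ell$ there are infinitely many $u\in G$ with $u^{-1}\ell\in K$.

Choose $R\geq1$ such that every geodesic whose pair of endpoints is in $K\cup\Supp(f)$ passes within $R$ of $1$. Let $0<\epsilon<1$, and let $\omega\subseteq G$ be a random set containing each element independently with probability $\epsilon$. Call $u$ a \emph{marker} of $(\ell,\omega)$ if $u^{-1}\ell\in K$ and $\omega\cap N_{10R}(u)=\{u\}$. Almost surely there is a marker. Let each $g\in G$ send the mass $f(g^{-1}\ell)$, divided equally among the markers nearest to $g$. This rule is measurable and invariant. By~\eqref{eq:MTP}, the integral of $f$ equals the integral of the expected mass received by $1$, and the received masses are absolutely convergent sums almost everywhere.

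We claim that a marker receives at least $-B$, where $B$ does not depend on $\epsilon$. Choose a geodesic $c$ representing $\ell$. All markers, and all $g$ with $f(g^{-1}\ell)\neq0$, are within $R$ of $c$. For two such points $g,u$, the numbers $d(g,u)$ and $|t_g-t_u|$ differ by at most $2R$. In particular, the parameters of distinct markers differ by more than $8R$. Given a marker $u$, let $I$ be the interval of real numbers which are at least as close to $t_u$ as to the parameter of any other marker. If $t_g$ is at distance more than $2R$ from the endpoints of $I$, then $g$ sends all of its mass to $u$ when $t_g\in I$, and none of it otherwise. So $u$ receives $\sum_{t_g\in I}f(g^{-1}\ell)$, up to a uniformly bounded error. For integers $s\leq t$, Lemma~\ref{lem:counting}~(1) gives
$$\sum_{s\leq t_g\leq t}f(g^{-1}\ell)\geq F_f(c(s),c(t))-C_f.$$
The right side is uniformly bounded below. Exhausting $I$ by finite intervals proves the claim.

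The element $1$ is a marker only if $\ell\in K$ and $1\in\omega$. Hence $\int f\,d\mu\geq-B\epsilon\|\mu\|$, and we let $\epsilon$ tend to $0$.
\end{proof}

\begin{coro}\label{coro:pairing}
There exists $C$ such that the following hold for every current $\mu$.
\begin{enumerate}
\item For every $f\in\cD$, we have $|\int f\,d\mu|\leq C\|F_f\|\,\|\mu\|$.
\item If $\phi\in\Out(G,\cA)$ has a representative $\Phi$ which is $a$-Lipschitz on $(\hG,\hd)$, with $a\geq1$, then $\|\phi(\mu)\|\leq Ca\|\mu\|$.
\end{enumerate}
\end{coro}

\begin{proof}
If $f$ is real and $|F_f|\leq b(1+F_0)$, then Lemma~\ref{lem:transfer} applies to $2bf_0\pm f$ and gives $|\int f\,d\mu|\leq2b\|\mu\|$. By Lemmas~\ref{lem:linear} and~\ref{lem:counting}~(3), we may take $b=C\|F_f\|$ for the real and imaginary parts of any $f\in\cD$. For $f=f_0\circ\Phi$ we may take $b=Ca$.
\end{proof}

\subsection{The spectrum outside the unit disc}

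Let $\cB$ be the completion of the normed space $\{F_f\mid f\in\cD\}$. By Corollary~\ref{coro:pairing}~(1), a current $\mu$ defines a continuous linear form $F_f\mapsto\int f\,d\mu$ on $\cB$. In this way we regard the linear span of $\Curr(G,\cA)$ as a subspace of $\cB^*$. The dual norm of a current is comparable to $\|\mu\|$, since $\|\mu\|$ is its value on $F_0$. On the compact set $\{\mu\mid\|\mu\|\leq r\}$, the topology of $\Curr(G,\cA)$ agrees with the weak-$*$ topology of $\cB^*$. In particular, a norm limit of currents is a current, and the convergence also holds in $\Curr(G,\cA)$.

Let $\Phi$ represent $\phi\in\Out(G,\cA)$. By Lemma~\ref{lem:linear} and Proposition~\ref{prop:LY}, the map $F\mapsto F\circ\Phi$ extends to a bounded invertible operator $T$ on $\cB$. Its adjoint satisfies $T^*\mu=\phi(\mu)$ for every current $\mu$.

\begin{prop}\label{prop:spectrum}
For every $\theta>1$, there is a decomposition $\cB^*=V_\theta\oplus V'_\theta$ into closed $T^*$-invariant subspaces with the following properties. The space $V_\theta$ is finite dimensional and the eigenvalues of $T^*$ on it have modulus at least $\theta$. The spectral radius of $T^*$ on $V'_\theta$ is less than $\theta$. The projection $\Pi_\theta$ onto $V_\theta$ is weak-$*$ continuous.
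\end{prop}

\begin{proof}
Let $z\in\CC$ with $|z|>1$, and choose $n$ with $|z|^n>5$. The forms $F\mapsto F(1,g)$ are continuous by Lemma~\ref{lem:linear}. Proposition~\ref{prop:LY}, applied to $\Phi^n$, therefore gives a closed subspace of finite codimension in $\cB$ on which $\|T^nF\|\leq5\|F\|$. On this subspace the operator
$$z^n-T^n=(z^{n-1}+z^{n-2}T+\cdots+T^{n-1})(z-T)$$
is bounded below, and hence so is $z-T$. Thus $z-T$ has finite dimensional kernel and closed range.

The index of a semi-Fredholm operator is locally constant, and $z-T$ is invertible for large $|z|$. So $z-T$ is Fredholm of index $0$ on the connected set $\{|z|>1\}$. By the analytic Fredholm theorem, the spectrum of $T$ in this set consists of isolated eigenvalues of finite algebraic multiplicity (see~\cite[Chapter~IV, \S5]{Kat}). Let $\Pi_\theta$ be the adjoint of the Riesz projection associated with the finitely many eigenvalues of modulus at least $\theta$.
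\end{proof}

\section{Stable and unstable currents}\label{sec:stable}

We still allow an arbitrary malnormal subgroup system $\cA$ and an arbitrary $\phi\in\Out(G,\cA)$. In this section we describe the currents whose \emph{growth rate}
$$\lambda_\phi(\mu)=\limsup_{n\to\infty}\|\phi^n(\mu)\|^{1/n}$$
is different from $1$. An ergodic current $\nu$ is \emph{expanding} if $\phi^p(\nu)=\lambda^p\nu$ for some $p\geq1$ and $\lambda>1$. For $\theta>1$, let $\cC_\theta=\Curr(G,\cA)\cap V_\theta$.

\begin{prop}\label{prop:simplex}
A current $\nu$ belongs to $\cC_\theta$ if and only if $\lambda_{\phi^{-1}}(\nu)\leq1/\theta$. Up to scaling, there are only finitely many expanding currents of growth rate at least $\theta$. They are linearly independent, and $\cC_\theta$ is the set of their nonnegative linear combinations.
\end{prop}

\begin{proof}
If $\nu\in V_\theta$, then $\lambda_{\phi^{-1}}(\nu)\leq1/\theta$ by the description of the eigenvalues on $V_\theta$. Conversely, we have
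$$\|(1-\Pi_\theta)\nu\|\leq C\,\big\|(T^*)^n|_{V'_\theta}\big\|\,\|\phi^{-n}(\nu)\|,$$
and the right side tends to $0$ if $\lambda_{\phi^{-1}}(\nu)\leq1/\theta$.

This characterization shows that the restriction of $\nu\in\cC_\theta$ to an invariant Borel set is again in $\cC_\theta$. Nonzero mutually singular currents are linearly independent. So $\nu$ cannot be cut into more than $\dim V_\theta$ nonzero pieces carried by disjoint invariant sets, and $\nu$ is a finite sum of ergodic elements of $\cC_\theta$. Two ergodic currents are proportional or mutually singular. Hence $\cC_\theta$ contains finitely many rays of ergodic currents, and they are linearly independent. These rays are permuted by $\phi$, so a power of $\phi$ fixes each of them. By the first assertion, they are exactly the rays of expanding currents of growth rate at least $\theta$.
\end{proof}

Let $\Delta_+(\phi,\cA)\subseteq\PCurr(G,\cA)$ be the increasing union of the simplices $\mathbb P\cC_\theta$ as $\theta$ decreases to $1$, and let $\Delta_-(\phi,\cA)=\Delta_+(\phi^{-1},\cA)$. By Proposition~\ref{prop:simplex},
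\begin{equation}\label{eq:minus}
\Delta_-(\phi,\cA)=\{[\mu]\mid\lambda_\phi(\mu)<1\}.
\end{equation}
In particular, the two sets are disjoint.

\begin{theo}\label{theo:soft}
Let $\cA$ be a malnormal subgroup system of $G$ and let $\phi\in\Out(G,\cA)$.
\begin{enumerate}
\item Let $\mu$ be a current with $\lambda=\lambda_\phi(\mu)>1$, and let $p\geq1$ be such that $\phi^p$ fixes the vertices of $\mathbb P\cC_\lambda$. There exists an integer $0\leq k<\dim V_\lambda$ such that $\phi^{pn}(\mu)/(n^k\lambda^{pn})$ converges to a nonzero current $\mu_\infty\in\cC_\lambda$, and $\phi^p(\mu_\infty)=\lambda^p\mu_\infty$.
\item Let $\cK\subseteq\PCurr(G,\cA)$ be a compact set on which $\lambda_\phi>1$. There exists $\theta>1$ such that every neighborhood of $\mathbb P\cC_\theta$ contains $\phi^n(\cK)$ for all large $n$.
\end{enumerate}
\end{theo}

\begin{proof}
(1) Since $\mu$ has growth rate $\lambda$, the vector $\Pi_\lambda\mu$ is nonzero and has no component associated with an eigenvalue of modulus greater than $\lambda$. The Jordan decomposition of $T^*$ on $V_\lambda$ gives, in the norm of $\cB^*$,
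\begin{equation}\label{eq:Jordan}
\frac{\phi^n(\mu)}{n^k\lambda^n}=\sum_{j=1}^s\zeta_j^nv_j+O(1/n).
\end{equation}
Here $k<\dim V_\lambda$ and $s\geq1$, the $\zeta_j$ are distinct complex numbers of modulus $1$, and $v_j\neq0$ satisfies $T^*v_j=\lambda\zeta_jv_j$.

Let $n$ tend to infinity along a sequence on which every $\zeta_j^n$ tends to $1$. We see that $\nu=\sum v_j$ is a norm limit of currents. So $\nu$ is a nonzero element of $\cC_\lambda$. The complex span of $\cC_\lambda$ is $T^*$-invariant and contains $\nu$, hence it contains each $v_j$. By the choice of $p$, the eigenvalues of $(T^*)^p$ on this span are positive real numbers. Therefore $\zeta_j^p=1$ for every $j$, and~\eqref{eq:Jordan} gives the result with $\mu_\infty=p^k\nu$.

(2) Regard $\cK$ as a set of currents of norm $1$. The open sets $\{\mu\mid\Pi_\theta\mu\neq0\}$ increase as $\theta$ decreases to $1$, and they cover $\cK$. So there is $\theta>1$ such that $\|\Pi_\theta\mu\|$ is bounded away from $0$ on $\cK$. By Proposition~\ref{prop:spectrum}, there are $0<\theta_2<\theta_1<\theta$ such that, for $\mu\in\cK$ and $n\geq0$,
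$$\|\Pi_\theta\phi^n(\mu)\|\geq C^{-1}\theta_1^n,\qquad\|(1-\Pi_\theta)\phi^n(\mu)\|\leq C\theta_2^n.$$
Thus, if $\mu_i\in\cK$ and $n_i\to\infty$, every accumulation point of $\phi^{n_i}(\mu_i)/\|\phi^{n_i}(\mu_i)\|$ lies in $V_\theta$. The conclusion follows from the compactness of $\PCurr(G,\cA)$.
\end{proof}

\section{The polynomial subgroups of an automorphism}\label{sec:poly}

We now prove Theorem~\ref{intro3}, and show that growth rates of currents relative to $\cA(\phi)$ stay away from $1$.

\subsection{Relative hyperbolicity of suspensions}

A \emph{suspension} is a group $M$ with a nonzero homomorphism $h\colon M\to\ZZ$, the \emph{height}, whose kernel $M^0$, the \emph{fiber}, is finitely generated. Subgroups carry the restriction of $h$, and $M^{(q)}$ denotes $h^{-1}(q\ZZ)$. A \emph{splitting} of $M$ is an action on a tree, without inversions and with finite quotient, whose vertex and edge stabilizers are suspensions. In this situation $M^0$ also acts with finite quotient. Conversely, if a group with a homomorphism to $\ZZ$ has such an action, its fiber is finitely generated.

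A suspension is \emph{polynomial} if, for all $\alpha\in M$ and $g\in M^0$, the word length of $\alpha^ng\alpha^{-n}$ in $M^0$ is bounded by a polynomial in $|n|$. For $u\in M^0$ and $n\geq1$, we have
\begin{equation}\label{eq:telescope}
(u\alpha)^n\alpha^{-n}=u\,(\alpha u\alpha^{-1})\cdots(\alpha^{n-1}u\alpha^{1-n}).
\end{equation}
So it suffices to check the condition for one $\alpha$ of nonzero height. In particular, $M$ is polynomial if its image in $\Out(M^0)$ is finite, for instance if $M^0$ is finite or two-ended.

We say that $M$ is \emph{good} if some $M^{(q)}$ is hyperbolic relative to a finite family of polynomial suspensions. The family may be empty or consist of the whole group. We use the following known results.

\begin{itemize}
\item[(R1)] Relative hyperbolicity passes to finite index subgroups, with the induced peripheral family. A peripheral subgroup may be replaced by a family relative to which it is itself hyperbolic~\cite[Corollary~1.14]{DS}. Hence $M$ is good if and only if $M^{(q)}$ is, and a suspension which is hyperbolic relative to good suspensions is good.

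\item[(R2)] In a relatively hyperbolic group, a virtually $\ZZ^2$ subgroup is parabolic. A two-ended subgroup which is not parabolic lies in a two-ended subgroup that can be added to the peripheral family~\cite{Osi}.

\item[(R3)] (Bigdely--Wise~\cite[Theorem~A]{BW}.) Let $M$ act on a tree with finite quotient. Suppose that each vertex group $M_v$ is relatively hyperbolic, and that each edge group is infinite and parabolic in both adjacent vertex groups. Consider the forest whose vertices are the pairs $(v,Q)$ with $Q$ maximal parabolic in $M_v$, and in which each edge $e$ of the tree joins the two pairs, at its endpoints, containing $M_e$. Its components are the \emph{parabolic trees}. Then $M$ is hyperbolic relative to the stabilizers of the parabolic trees.

\item[(R4)] (Dahmani--Li~\cite[Proposition~1.13, Corollary~2.3]{DL}, see also~\cite[Section~3]{AGH}.) Let $H=B_1*\cdots*B_s*\FF_r$ be finitely generated, with $B_i$ nontrivial and $\FF_r$ free of rank $r$. The \emph{rank} of the free factor system $\cF=\{[B_1],\ldots,[B_s]\}$ is $r+s$. Suppose that $r+s\geq2$ and that $\cF$ is not \emph{sporadic}, that is, $(r,s)\neq(0,2),(1,1)$. Let $\Psi$ be an automorphism preserving $\cF$, no power of which preserves a larger proper free factor system. Then there is a finite malnormal family of subgroups $H_j$ such that each $B_i$ is conjugate into some $H_j$, the Kurosh decomposition of each $H_j$ has rank less than $r+s$, and the mapping torus of a power of $\Psi$ is hyperbolic relative to the normalizers of the $H_j$, which are suspensions with fibers $H_j$.
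\end{itemize}

\begin{lem}\label{lem:combination}
Suppose that $M$ has a splitting whose vertex groups are good and whose edge groups have finite or two-ended fibers. Then $M$ is good.
\end{lem}

\begin{proof}
After passing to some $M^{(q)}$, each vertex group is hyperbolic relative to polynomial suspensions. The edge groups are virtually $\ZZ$ or $\ZZ^2$. By (R2), we can make them parabolic by adding peripheral suspensions with finite fibers. By (R3), it remains to show that the stabilizer $Q$ of a parabolic tree is polynomial.

The group $Q$ acts on this tree with finite quotient, so it is a suspension with a splitting whose vertex groups are polynomial. Choose $q\neq0$ such that every vertex and edge group of this splitting contains an element of height $q$. For $\alpha,\beta\in Q$ of height $q$, write $\alpha\sim\beta$ if the length of $\alpha^n\beta^{-n}$ in $Q^0$ is bounded by a polynomial in $|n|$. This is an equivalence relation. By~\eqref{eq:telescope}, two elements of height $q$ fixing a common vertex are equivalent. Since the tree is connected, all elliptic elements of height $q$ are equivalent. If $\alpha$ is one of them and $g\in Q^0$, then $\alpha\sim g\alpha g^{-1}$. This says that $\alpha^ng\alpha^{-n}$ has polynomially bounded length.
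\end{proof}

Consider a splitting whose tree is bipartite, with black and white vertices. We call a white vertex $w$ a \emph{free product vertex} if there are a finite normal subgroup $E_w$ of $M_w$ fixing every edge at $w$, and a decomposition
$$M_w^0/E_w=B_1*\cdots*B_s*\FF_r,$$
such that $e\mapsto M_e^0/E_w$ is a bijection from the set of edges at $w$ with $M_e^0\neq E_w$ onto the set of conjugates of the $B_i$. We choose these data equivariantly, and call $r+s$ the \emph{rank} of $w$.

\begin{lem}\label{lem:freeproduct}
Suppose that $M$ has a bipartite splitting in which the black vertex groups are good and the white vertices are free product vertices. Then $M$ is good.
\end{lem}

\begin{proof}
We use lexicographic induction on the pair formed by the largest rank $\rho$ of a white vertex and the number of $M^0$-orbits of white vertices of rank $\rho$. Passing to $M^{(q)}$ does not change this pair. By Lemma~\ref{lem:combination}, we may always \emph{cut} along an invariant set of edges with finite fibers, that is, remove these edges and replace $M$ by the stabilizers of the remaining components. This does not increase the pair. So we may assume that no edge at a white vertex $w$ satisfies $M_e^0=E_w$.

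If $\rho\leq1$, every white vertex has at most one edge. Then either the tree has a unique black vertex, which is fixed by $M$, or it is a single white vertex with finite or two-ended fiber. In both cases $M$ is good.

Let $w$ have rank $\rho\geq2$, and put $H=M_w^0/E_w$ and $\cF=\{[B_i]\}$. Let $\cF'\geq\cF$ be maximal among the proper free factor systems of $H$ preserved by some $M_w^{(q)}$ (see~\cite[Lemma~1.4]{DL}). We pass to $M^{(q)}$ for a sufficiently divisible $q$. For $[A]\in\cF'$, let $\rho(A)\geq1$ be the rank of the decomposition of $A$ induced by $\cF$. Then
\begin{equation}\label{eq:rank}
\rho=\operatorname{rank}(\cF')+\sum_{[A]\in\cF'}(\rho(A)-1).
\end{equation}

Suppose first that $\cF'$ is sporadic. The Bass--Serre tree of the associated one-edge free splitting of $H$ is invariant under the automorphisms preserving $\cF'$, so $M_w$ acts on it. For each edge $e$ at $w$, the nontrivial group $M_e^0/E_w$ fixes a unique vertex of this tree. Replace $w$ by the tree, attach $e$ at that vertex, and do so equivariantly on the orbit of $w$. The new edges have finite fibers, and we cut along them. The new vertices become free product vertices of ranks $\rho(A)<\rho$, so the induction hypothesis applies.

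Suppose now that $\cF'$ is not sporadic. Apply (R4) to $(H,\cF')$. Since $E_w$ is finite, $M_w$ is hyperbolic relative to the preimages of the normalizers of the $H_j$. For each edge $e$ at $w$, the group $M_e^0/E_w$ lies in a unique conjugate of some $H_j$. This conjugate is normalized by $M_e$, so $M_e$ is parabolic in $M_w$. Regard the vertex groups outside the orbit of $w$ as hyperbolic relative to themselves. By (R3) and (R1), it suffices to show that the stabilizer of each parabolic tree is good.

The vertices of a parabolic tree which do not come from the orbit of $w$ keep their stabilizers and their edges. The others have fibers which, modulo a finite normal subgroup, are conjugates of the $H_j$. By malnormality, $H_j$ contains every subgroup in $\cF'$ that it meets nontrivially, and each class in $\cF'$ contributes at most one factor to the Kurosh decomposition of $H_j$. Decomposing these factors according to $\cF$, we see that the new vertices are free product vertices. By (R4) and~\eqref{eq:rank}, their ranks are less than $\rho$. The induction hypothesis applies again.
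\end{proof}

\begin{prop}\label{prop:good}
Every suspension $M$ whose fiber $G$ is hyperbolic is good.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to fibers with at most one end.} Suppose that $G$ splits nontrivially over a finite group, and let $k$ be the least order of such a group. By accessibility (see~\cite[Section~3.3]{GL2}), there is a minimal $G$-tree $S$ whose edge stabilizers have order $k$ and whose vertex stabilizers do not split over groups of order at most $k$. Let $\mathcal E$ be the set of edge stabilizers, and let $\mathcal V$ be the set of vertex stabilizers of order greater than $k$, finite or not.

Both sets are invariant under all automorphisms of $G$. Indeed, let $S'$ be obtained from $S$ by twisting the action by an automorphism. The trees $S$ and $S'$ have the same elliptic subgroups, and $\mathcal V$ is the set of maximal elliptic subgroups of order greater than $k$. There is an equivariant map $S\to S'$ sending edges to segments, and it is onto by minimality. So every edge stabilizer of $S'$ contains an edge stabilizer of $S$, and equals it since both have order $k$. The converse holds by symmetry.

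For $E\in\mathcal E$, let $S_E$ be the subtree fixed by $E$. Every edge of $S$ lies in exactly one of these subtrees, and a vertex lying in two of them has its stabilizer in $\mathcal V$. Hence the bipartite graph with black vertex set $\mathcal V$ and white vertex set $\mathcal E$, in which $V$ and $E$ are adjacent when $E\subseteq V$, is a tree. The group $M$ acts on it by conjugation, and $G$ has finitely many orbits of edges. The groups $V$ are quasiconvex in $G$, hence hyperbolic. The normalizers $N_G(E)$ and $N_V(E)$ of a finite subgroup are also quasiconvex, hence finitely generated. So this action is a splitting of $M$.

The group $N_G(E)/E$ acts on $S_E$ with finite quotient and trivial edge stabilizers. Its nontrivial vertex stabilizers are the nontrivial groups $N_V(E)/E$ with $E\subseteq V\in\mathcal V$. Thus every white vertex is a free product vertex. By Lemma~\ref{lem:freeproduct}, it suffices to treat the suspensions with fibers $V\in\mathcal V$. These groups do not split over groups of order at most $k$. The orders of the finite subgroups of $G$ are bounded, so after finitely many repetitions we reach fibers which are finite or one-ended. In particular, the proposition holds when $G$ is virtually free.

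\medskip
\emph{Step 2: virtual surface groups.} Suppose that $G$ has a finite index subgroup $G_0$ which is the fundamental group of a closed orientable hyperbolic surface. We may take $G_0$ characteristic. Choose $t\in M$ of nonzero height whose image in $M/G_0$ is central, and consider the mapping class induced by $t$.

If it is pseudo-Anosov, then $M$ is hyperbolic by Thurston's hyperbolization theorem. If it has finite order, the centralizer of $G_0$ in $M$ is a two-ended normal subgroup on which $h\neq0$. It contains an infinite cyclic subgroup which is normal in $M$, and hence central because $h$ is injective on it. So $M$ is polynomial. In the remaining case, the canonical reduction system of $t$ is nonempty. It is preserved by the image of $M$ in $\Out(G_0)$, which commutes with the class of $t$. Hence $M$ acts on the dual tree, with two-ended edge fibers and virtually free vertex fibers. We conclude by Step~1 and Lemma~\ref{lem:combination}.

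\medskip
\emph{Step 3: the other one-ended groups.} The group $M$ acts on the canonical JSJ tree of $G$ constructed by Bowditch~\cite{Bow1}. Its edge stabilizers in $G$ are two-ended, and its vertex stabilizers in $G$ are virtually free or rigid. A rigid vertex group has only finitely many outer automorphisms preserving the conjugacy classes of the incident edge groups (see~\cite[Section~5]{Lev1}), so the corresponding vertex group of $M$ is polynomial. The other vertex groups are good by Step~1. Apply Lemma~\ref{lem:combination}.
\end{proof}

\subsection{Flaring of relative currents}\label{sec:flaring}

Let $\Phi$ represent $\phi\in\Out(G)$. By Proposition~\ref{prop:good}, there is a power $\Psi=\Phi^q$, with outer class $\psi$, such that
$$M=G\rtimes\langle t\rangle,\qquad tgt^{-1}=\Psi(g),\qquad h(t)=1,$$
is hyperbolic relative to polynomial suspensions $Q_1,\ldots,Q_m$. Taking $q$ sufficiently divisible, we may assume that $h(Q_j)=\ZZ$ for every $j$. By (R1), we may discard the $Q_j$ with finite fiber. Put $P_j=Q_j\cap G$ and $\cP=\{[P_1],\ldots,[P_m]\}$. Each $[P_j]$ is fixed by $\psi$.

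\begin{lem}\label{lem:quasiconvex}
The set $\cP$ is a malnormal subgroup system of $G$.
\end{lem}

\begin{proof}
Almost malnormality is inherited from the $Q_j$, so we only need to prove that $P=P_j$ is quasiconvex. Let $\alpha\in Q_j$ have height $1$, and let $\Theta(x)=\alpha^{-1}x\alpha$. Take $g\in P$ and $x\in[1,g]$. By stability of quasigeodesics, there are points $x_n\in[1,\Theta^n(g)]$, for $n\in\ZZ$, such that $x_0=x$ and $d(x_{n+1},\Theta(x_n))\leq C$, with $C$ independent of $g$ and $x$. The sequence $y_n=\alpha^nx_n$ has bounded steps in $M$ and satisfies $h(y_n)=n$. It is therefore a quasigeodesic of $M$ with uniform constants.

Since $Q_j$ is polynomial, the points $1$ and $\Theta^n(g)$ are joined by a path of length polynomial in $|n|$ which stays in a bounded neighborhood of $P$. By hyperbolicity of $G$, we get $d(x_n,P)=O(\log|n|)$ as $|n|\to\infty$~\cite[Proposition~III.H.1.6]{BH}. So, for large $N$, there are points $z_\pm\in Q_j$ at distance $O(\log N)$ from $y_{\pm N}$. Join each of them by a geodesic of $M$ to a nearest point of the sequence $(y_n)$. The two geodesics have length $O(\log N)$ and lie at heights $\pm N+O(\log N)$. For $N$ large, we thus obtain a quasigeodesic from $z_-$ to $z_+$ which passes through $x$ and whose constants do not depend on $g$ or $x$.

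A quasigeodesic with endpoints in a peripheral subgroup stays uniformly close to that subgroup~\cite[Lemma~4.15]{DS}. Hence $x$ is uniformly close in $M$ to a point of $Q_j$. That point has bounded height, so $x$ is uniformly close to $P$ in $M$. Since balls of $M$ are finite, $d(x,P)$ is uniformly bounded.
\end{proof}

From now on in this section, $\hd$, $F_0$ and the norm of currents are relative to $\cP$.

\begin{prop}\label{prop:flaring}
There exists $C$ such that, for every $\mu\in\Curr(G,\cP)$ and all integers $a<b$,
$$\sum_{k=a}^b\|\psi^k(\mu)\|\leq C\big(\|\psi^a(\mu)\|+\|\psi^b(\mu)\|\big).$$
\end{prop}

\begin{proof}
Take the Cayley graph of $M$ for the generators of $G$ together with $t$, and add a cone vertex over each left coset of each $Q_j$. The resulting graph $\Gamma$ is hyperbolic and fine~\cite{Bow2,Hru}. By the linear isoperimetric inequality, a closed path of length $n$ is, as a $1$-cycle, a sum of at most $Cn$ circuits of length at most $C$. By fineness, these circuits fall into finitely many $M$-orbits.

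Let $\Gamma_k$ be the subgraph spanned by $h^{-1}(k)$ and all the cone vertices, with its own path metric $d_k$. Since $h(Q_j)=\ZZ$, the graph $\Gamma_0$ is the coned-off Cayley graph of $(G,\cP)$, and $\Gamma_k=t^k\Gamma_0$. Define the height of an edge of $\Gamma$ as the largest height of an endpoint lying in $M$. For a finite $1$-cycle $z$, let $z_{\leq k}$ be its part on the edges of height at most $k$. The boundary of $z_{\leq k}$ is supported on the vertices of $\Gamma_k$. Let $N_k(z)$ be the least $\ell^1$-norm of a $1$-chain of $\Gamma_k$ with the same boundary. The function $\sum_kN_k$ is finite, subadditive and $M$-invariant. By the previous paragraph, every closed path $z$ satisfies
\begin{equation}\label{eq:area}
\sum_{k\in\ZZ}N_k(z)\leq C\operatorname{length}(z).
\end{equation}

For $x\in G$ put $x_k=xt^k$, and for $x\in\partial(gP_j)$ let $x_k$ be the cone vertex over $gQ_j$. Let $(x,y)$ be an element of $G\times G$ or a finite line, and set $\delta_k=d_k(x_k,y_k)$. Translating by $t^{-k}$ shows that $\delta_k$ and $\hd(\Psi^{-k}x,\Psi^{-k}y)$ agree up to a uniform multiplicative constant.

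Form a closed path $z$ from a geodesic of $\Gamma_a$ joining $x_a$ to $y_a$, a geodesic of $\Gamma_b$ joining $y_b$ to $x_b$ and, when $x,y\in G$, the two paths $(x_k)$ and $(y_k)$ with $a\leq k\leq b$. For $a\leq k<b$, the boundary of $z_{\leq k}$ is $y_k-x_k$, so $N_k(z)=\delta_k$. By~\eqref{eq:area},
$$\sum_{k=a}^b\delta_k\leq C(\delta_a+\delta_b)+C(b-a),$$
and the last term can be omitted for a finite line. Change the signs of the indices and use Lemma~\ref{lem:counting}~(3). We find $C'$, independent of $a$ and $b$, such that
$$f=C'(f_0\circ\Psi^a+f_0\circ\Psi^b)-\sum_{k=a}^bf_0\circ\Psi^k$$
satisfies the hypotheses of Lemma~\ref{lem:transfer}. That lemma gives the result.
\end{proof}

\begin{coro}\label{coro:gap}
There exists $\theta>1$ such that every nonzero $\mu\in\Curr(G,\cP)$ satisfies either $\|\psi^n(\mu)\|=O(\theta^{-n})$, or $\|\psi^n(\mu)\|\geq c\theta^n$ for some $c>0$ and all $n\geq0$. The same holds for $\psi^{-1}$.
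\end{coro}

\begin{proof}
Put $u_n=\|\psi^n(\mu)\|$, and let $C>1$ be given by Proposition~\ref{prop:flaring}. If $\sum_{n\geq0}u_n$ converges, its tails $r_n=\sum_{k\geq n}u_k$ satisfy $r_n\leq Cu_n$, so $r_{n+1}\leq(1-1/C)r_n$. If it diverges, its partial sums satisfy $s_n\leq C(u_0+u_n)$, hence $s_n\leq2Cu_n$ for large $n$. Then $s_{n-1}\leq(1-\frac1{2C})s_n$ and $u_n\geq s_n/(2C)$. Take $\theta=(1-\frac1{2C})^{-1}$. The argument for $\psi^{-1}$ is identical.
\end{proof}

For $g\in G$ of infinite order, let $\eta_g$ be the counting measure on the orbit of $(g^{-\infty},g^{+\infty})$ under $G$ and the flip. We have $\phi(\eta_g)=\eta_{\Phi(g)}$. The number of translates of the axis of $g$ which meet a fixed ball is $O(|g|_\infty)$. So, relative to any fixed malnormal subgroup system, $\eta_g$ restricts to a current with
\begin{equation}\label{eq:rational}
\|\eta_g\|\leq C|g|_\infty.
\end{equation}

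\begin{proof}[Proof of Theorem~\ref{intro3}]
Elements of finite order and elements conjugate into some $P_j$ grow polynomially under $\phi$ and $\phi^{-1}$. Let $g$ be any other element. Its axis is nonperipheral, as are the images of this axis under the powers of $\Psi$. By Lemma~\ref{lem:transition}, we have $\|\psi^n(\eta_g)\|\geq1$ for all $n\in\ZZ$. By Corollary~\ref{coro:gap} and~\eqref{eq:rational}, the element $g$ grows exponentially under $\psi^{\pm1}$, hence under $\phi^{\pm1}$.

Let $H$ be an infinite subgroup all of whose elements grow polynomially under $\phi$. It contains elements of infinite order, and each of them lies in a unique conjugate of some $P_j$. Suppose that two of them, $a$ and $b$, lie in distinct such subgroups. For large $n$, the element $a^nb^n$ has infinite order and its axis is close to the nonperipheral line $(b^{-\infty},a^{+\infty})$. Since $\partial^2(G,\cP)$ is open, $a^nb^n$ grows exponentially, a contradiction. So all elements of infinite order of $H$ lie in a single conjugate $P$ of some $P_j$. By almost malnormality, $H\subseteq P$.

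Therefore $\cA(\phi)=\cP$, and in the same way $\cA(\phi^{-1})=\cP$. The remaining assertions follow from Lemma~\ref{lem:quasiconvex} and the construction of $\cP$.
\end{proof}

\section{North-South dynamics}\label{sec:main}

In this section, $\phi\in\Out(G)$ is exponentially growing and $\cP=\cA(\phi)$. By its definition, this system is $\phi$-invariant. We set $\Delta_\pm(\phi)=\Delta_\pm(\phi,\cP)$.

\subsection{Dynamics relative to the polynomial subgroups}\label{sec:NS}

\begin{proof}[Proof of Theorem~\ref{intro1}~(1) and (2)]
By Corollary~\ref{coro:gap}, there is $\theta_0>1$ such that neither $\lambda_\phi$ nor $\lambda_{\phi^{-1}}$ takes a value in $(1/\theta_0,\theta_0)$ on a nonzero current of $\Curr(G,\cP)$. Every expanding current thus has growth rate at least $\theta_0$. By Proposition~\ref{prop:simplex}, the set $\Delta_+(\phi)=\mathbb P\cC_{\theta_0}$ is a finite dimensional $\phi$-invariant simplex. The same holds for $\Delta_-(\phi)$. Let $p$ be such that $\phi^p$ fixes the vertices of both.

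By~\eqref{eq:minus}, the two simplices are disjoint, and $\lambda_\phi\geq\theta_0$ outside $\Delta_-(\phi)$. Assertion~(1) now follows from Theorem~\ref{theo:soft}~(2), applied to $\phi$ and to $\phi^{-1}$. Theorem~\ref{theo:soft}~(1) gives~\eqref{eq:asympt}. There $\lambda$ is the modulus of an eigenvalue of $T^*$ on $V_{\theta_0}$ and $k<\dim V_{\theta_0}$, so only finitely many pairs occur. If $g$ is exponentially growing, the proof of Theorem~\ref{intro3} shows that $\eta_g$ grows exponentially under both $\phi$ and $\phi^{-1}$. Hence both simplices are nonempty.

Finally, $\phi^p$ acts on the cone over $\Delta_-(\phi)$ by a diagonal matrix with positive diagonal entries, so its forward orbits in $\Delta_-(\phi)$ converge too. Backward orbits are treated by exchanging $\phi$ and $\phi^{-1}$.
\end{proof}

\subsection{The poles are geodesic currents}\label{sec:poles}

\begin{proof}[Proof of Theorem~\ref{intro1}~(3)]
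By symmetry, it suffices to consider an expanding current $\nu\in\Curr(G,\cP)$. Replacing $\phi$ by a power, we assume that $\phi(\nu)=\lambda\nu$ with $\lambda>1$, and that $\phi$ fixes each $[P_j]$. Extend $\nu$ by zero to $\partial^2G$. Fix $P=P_j$ and a word length $|\cdot|$ on $P$. We must show that every $\ell_0\in\partial^2P$ has a neighborhood of finite measure.

The quasiconvex subgroup $P$ acts properly discontinuously and cocompactly on $\partial G-\partial P$~\cite{Swe}. Choose a compact subset $D$ whose $P$-translates cover this set, and an integer $k$ such that no point lies in $uD$ for more than $k$ elements $u\in P$. Put
$$D_s=\partial P\cup\bigcup_{u\in P,\ |u|\geq s}uD,\qquad m(s)=\nu(D\times D_s).$$
The compact sets $D\times D_s$ decrease to $D\times\partial P$, which lies in the open set $\partial^2(G,\cP)$. So there is an integer $s_0\geq1$ such that, for $s\geq s_0$, they lie in that open set and $m(s)$ is finite.

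We claim that $m(s)=O(s^{-2})$. Since the suspension of $P$ is polynomial, we can choose $n\geq1$, a number $a\geq1$ and a representative $\Theta$ of $\phi^n$ preserving $P$, such that $\Theta|_P$ is $a$-Lipschitz and $\lambda^n\geq k(2a)^2$. Cover $\Theta^{-1}(D)$ by translates $u_1D,\ldots,u_rD$, with distinct $u_i\in P$. Since $|\Theta^{-1}(u)|\geq|u|/a$, we have $u_i^{-1}\Theta^{-1}(D_{2as})\subseteq D_s$ as soon as $s\geq2\max|u_i|$. For large $s$, it follows that
$$\lambda^nm(2as)=\nu\big(\Theta^{-1}(D)\times\Theta^{-1}(D_{2as})\big)\leq\sum_i\nu\big((D\cap u_i^{-1}\Theta^{-1}(D))\times D_s\big)\leq k\,m(s).$$
The last inequality holds because the translates of $\Theta^{-1}(D)$ also have multiplicity at most $k$. Thus $m(2as)\leq(2a)^{-2}m(s)$, which proves the claim. In particular $\nu(D\times\partial P)=0$. By invariance under $P$ and the flip, almost every line has both endpoints outside $\partial P$.

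Let $W$ be a compact neighborhood of $\ell_0$ in $\partial^2G$. For fixed $v\in P$, the diameter of $u(D\cup vD)$ tends to $0$ as $u$ tends to infinity in $P$. So only finitely many of the closed sets $uD\times uvD$ with $|v|<s_0$ meet $W$. None of them contains $\ell_0$, and we shrink $W$ so that it misses all of them. We have
$$\nu(W)\leq\sum_{u\in P}\nu\big(W\cap(uD\times\partial G)\big)=\int_{D\times\partial G}\#\{u\in P\mid u\ell\in W\}\,d\nu(\ell).$$
Let $\ell=(\xi,\eta)\in D\times vD$. If $|v|<s_0$, the integrand vanishes. In general, $u\ell\in W$ forces $u^{-1}$ to be uniformly close to $[1,\xi]\cup[1,v]\cup[v,\eta]$. As $D$ is compact and disjoint from $\partial P$, rays from $1$ to $D$ leave any given neighborhood of $P$ for good after a bounded time. So the integrand is at most $C|v|$. Therefore
$$\nu(W)\leq C\Big(s_0\,m(s_0)+\sum_{s\geq s_0}m(s)\Big)<\infty.\qedhere$$
\end{proof}

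\subsection{Dynamics relative to smaller subgroup systems}\label{sec:smaller}

Let $\cA\leq\cP$ be a $\phi$-invariant malnormal subgroup system. Norms of currents are now taken relative to $\cA$, unless they carry a subscript. The set $K_{PG}(\phi)$ of classes of currents supported in $\partial^2\cP$ is closed in $\PCurr(G,\cA)$. Hence the sets $\hD_\pm(\phi)$ are compact.

\begin{lem}\label{lem:KPG}
If $[\mu]\in K_{PG}(\phi)$, then $\|\phi^n(\mu)\|$ is bounded by a polynomial in $|n|$.
\end{lem}

\begin{proof}
We may assume that $\phi$ fixes every class in $\cP$ and in $\cA$. The subgroups in $\cA$ which are contained in $P_j$ form a malnormal subgroup system $\cA_j$ of the hyperbolic group $P_j$, and $\partial^2(P_j,\cA_j)=\partial^2P_j\cap\partial^2(G,\cA)$. Let $\mu_j$ be the restriction of $\mu$ to this set. Since $\partial^2P_j$ is open and closed in $\partial^2\cP$, the function $\sum_j\|\mu_j\|_{\cA_j}$ is continuous and positive on the nonzero currents supported in $\partial^2\cP$. By compactness, it is comparable to $\|\mu\|$ on these currents.

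Let $\Theta$ be a representative of $\phi$ preserving $P_j$. For $[A]\in\cA_j$, almost malnormality gives $\Theta(A)=uAu^{-1}$ with $u\in P_j$. Then $\Theta^n(A)=u_nAu_n^{-1}$, where $u_n=\Theta^{n-1}(u)\cdots\Theta(u)u$ has polynomially bounded length. The images under $\Theta^n$ of the generators of $P_j$ also have polynomially bounded length. So the Lipschitz constant of $\Theta^n$ for the relative metric of $(P_j,\cA_j)$ is polynomially bounded. Apply Corollary~\ref{coro:pairing}~(2) to $(P_j,\cA_j)$, and argue in the same way for $\phi^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro2}]
An expanding current on $(G,\cA)$ is ergodic, and by Lemma~\ref{lem:KPG} it is not carried by $\partial^2\cP$. So it gives no mass to $\partial^2\cP$, and it is an expanding current on $(G,\cP)$. The converse holds by Theorem~\ref{intro1}~(3). Hence $\Delta_\pm(\phi,\cA)=\Delta_\pm(\phi)$.

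Write $\mu=\mu'+\mu''$, where $\mu'$ is the restriction of $\mu$ to $\partial^2(G,\cP)$ and $\mu''$ is carried by $\partial^2\cP$. This decomposition commutes with $\phi$, and $\|\mu'\|_\cP\leq C\|\mu\|$. If $[\mu]\notin\hD_-(\phi)$, then $\mu'\neq0$ and $[\mu']\notin\Delta_-(\phi)$. By Theorem~\ref{intro1}~(2), we obtain $\lambda_\phi(\mu)>1$. Theorem~\ref{theo:soft}, applied to $(G,\cA)$, now gives both~\eqref{eq:asympt} and the uniform attraction of compact sets. The argument for $\phi^{-1}$ is the same.

If $[\mu]\in\hD_-(\phi)$, then $\mu'$ is a nonnegative combination of expanding currents for $\phi^{-1}$, so $\phi^n(\mu')$ tends to $0$. The current $\mu''$ grows at most polynomially by Lemma~\ref{lem:KPG}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro4}]
By Theorem~\ref{intro3} and its proof, the current $\eta_g$ grows exponentially. By Theorem~\ref{intro2}, it satisfies~\eqref{eq:asympt} in $\Curr(G,\varnothing)$. Stable word length extends to a continuous homogeneous function $\Lambda$ on $\Curr(G,\varnothing)$ (see~\cite{EPS} for torsion-free groups and~\cite[Theorem~3.16]{CRS} in general). With our normalization of $\eta_g$, this means that $|\phi^n(g)|_\infty=\kappa\Lambda(\phi^n(\eta_g))$ for a constant $\kappa>0$ independent of $n$. So the limit exists. It is positive by~\eqref{eq:rational}, because $\mu_\infty\neq0$.
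\end{proof}

\begin{rmq}
Theorem~\ref{theo:soft} holds for every invariant system $\cA$, but one cannot expect North-South dynamics when $\cA$ contains exponentially growing elements. Let $G=A*B$, let $\Phi$ preserve both factors, and let $\cA=\{[A],[B]\}$. All powers of $\Phi$ are uniformly Lipschitz for $\hd$. By Corollary~\ref{coro:pairing}~(2), every orbit in $\Curr(G,\cA)$ is bounded and $\Delta_\pm(\phi,\cA)=\varnothing$, even when $\cA(\phi)=\varnothing$.
\end{rmq}

\end{document}
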